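\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\rval}{\mathrm{val}_+}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{\bfseries Parallel Repetition for All\\ Monogamy-of-Entanglement Games}
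\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a monogamy-of-entanglement game, two separated players try to predict the outcome of a
measurement that a referee performs on a state of their making. Exponential decay under parallel
repetition has been known for particular games, and for games whose measurements have small overlap.
We prove it for all of them: every monogamy-of-entanglement game $G$ satisfies
\[
  \val(G^{\ot n})\le \val(G)^{n/3}.
\]
The bound does not depend on the dimension or on the number of questions or answers. For $k$ players
we obtain the exponent $1/(k+1)$, even with correlated questions and quantum answers, provided that
the referee tests each player separately. In that generality no exponent above $1/k$ is possible.

The proof adapts the analytical method of Dinur and Steurer. We define a relaxed value that is exactly
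multiplicative, and show by complex interpolation that it lies between the value and its cube root.

We also determine the error rate that each such game tolerates under repetition, and we show that
repetition amplifies every uncloneable encryption scheme whose average ciphertext is independent of
the key.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{monogamy-of-entanglement game} $G$ \cite{TFKW13} consists of a distribution over questions
$\theta$ and, for each question, a measurement $\{F^\theta_x\}_x$ on a quantum register $R$. Its
\emph{value} is
\begin{equation}\label{eq:value}
  \val(G)=\sup\ \E_\theta\sum_x\bra\psi F^\theta_x\ot B^\theta_x\ot C^\theta_x\ket\psi ,
\end{equation}
where $\psi$ ranges over finite-dimensional tripartite states, and $\{B^\theta_x\}_x$ and
$\{C^\theta_x\}_x$ range over measurements. Behind this formula is the following interaction. Bob and
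Charlie prepare $\psi$, hand the register $R$ to a referee, and separate. The referee draws $\theta$,
measures $R$, and announces $\theta$. The players win if both name her outcome.

In the \emph{parallel repetition} $G^{\ot n}$ the referee receives $n$ registers and measures them
according to $n$ independent questions. The players see all the questions, and each must name all $n$
outcomes. They may entangle the $n$ registers with each other, and each answer may depend on every
question.

\medskip
These games express the fact that quantum information cannot be held in two places at once. They
underlie security proofs for position verification and one-sided device-independent key distribution
\cite{TFKW13}, and for uncloneable encryption and related primitives \cite{BL20,CV22,AKL23}. In many of
these proofs the security parameter is the number of repetitions, so one needs the value to decay
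exponentially. For two-prover games with a classical referee there are general theorems of this kind,
due to Raz \cite{Raz98} and, very recently, for entangled provers \cite{OAI26a}. For monogamy games the
decay has instead been derived from special properties of the measurements, and statements about general
games have taken it as a hypothesis \cite[Theorem~5]{ES26}. To our knowledge it was open whether
$\val(G)<1$ suffices.

\subsection{Our Contribution}

We show that it does, at a rate that is optimal up to a factor of three.

\begin{theorem}[Repetition of monogamy-of-entanglement games]\label{thm:main}
For every monogamy-of-entanglement game $G$ and every $n\ge1$,
\[
  \val(G)^n\le\val(G^{\ot n})\le\val(G)^{n/3}.
\]
\end{theorem}

The left inequality comes from playing the copies independently. The right one is useful at both ends of
the scale. If $\val(G)=1-\eps$, then $O(1/\eps)$ repetitions bring the value below $1/2$. Ordinary
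two-prover games can need $\Omega(1/\eps^2)$ repetitions, with or without entanglement \cite{Raz11,KR10}.
If $\val(G)$ is tiny, then the rate of decay improves accordingly.

\paragraph{More players and more general referees.}
The proof applies to a larger class, which we call \emph{monogamy games} (Definition~\ref{def:game}).
There are $k$ players, who may receive different and arbitrarily correlated classical questions, and who
may answer with quantum registers. The restriction is that the referee tests each player separately,
against data that she extracts from $R$, and accepts if all tests pass.

\begin{theorem}[Product bound]\label{thm:general}
Any $k$-player monogamy games $G_1,\dots,G_n$ satisfy
\[
  \val(G_1\ot\cdots\ot G_n)\le\prod_{i=1}^n\val(G_i)^{1/(k+1)}.
\]
\end{theorem}

Theorem~\ref{thm:main} is a special case with $k=2$. The exponent cannot be raised above $1/k$, even when
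all the games are equal (Appendix~\ref{app:hat}). The restriction to separate tests cannot be dropped.
Without it the class would contain the games of Kempe and Regev \cite{KR10}, which violate any such bound.

\paragraph{Few errors.}
Honest devices are noisy, so a protocol has to accept some wrong answers. Let $\err(G)$ be the infimum,
over all strategies for one copy of $G$, of the expected number of players who fail their test. By playing
independently, the players can keep the number of failures per copy close to $\err(G)$. No joint strategy
does better.

\begin{theorem}[Error threshold]\label{thm:errors}
Let $G$ be a $k$-player monogamy game. For any strategy in $G^{\ot n}$, let $Z$ be the number of failures
among the $kn$ tests. Then for every $\delta>0$,
\[
  \Pr\bigl[Z\le(\err(G)-\delta)\,n\bigr]\le\exp\Bigl(-\frac{2\delta^2n}{k^2(k+1)}\Bigr).
\]
\end{theorem}

\paragraph{Uncloneable encryption.}
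Consider a scheme that encrypts a random message $x$ under an independent random key $\theta$ as a state
$\rho_{\theta,x}$. In a \emph{cloning attack} \cite{BL20}, an arbitrary channel splits the ciphertext among
$k$ parties. They then learn the key, and each must output $x$. The \emph{cloning probability} is the
supremum of the probability that all of them succeed. Call the scheme \emph{balanced} if
$\E_x\rho_{\theta,x}$ does not depend on $\theta$. This holds, for example, whenever the key selects a
decomposition of the whole space into orthogonal subspaces of equal dimension, and a uniform message is
sent as the maximally mixed state on its subspace.

\begin{corollary}[Amplification of uncloneability]\label{cor:cloning}
If a balanced scheme has cloning probability $c$, then $n$ independent copies of it have cloning
probability at most $c^{\,n/(k+1)}$.
\end{corollary}

This is not a formal consequence of Theorem~\ref{thm:general}. A cloning attack cannot choose the state of
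the referee's register, and the associated monogamy game may have value $1$ although $c$ is small.

\subsection{High Level Proof Overview}

We follow the method that Dinur and Steurer \cite{DS14} introduced for projection games. They view a
strategy for $G\ot H$ as an unnormalized strategy for $G$, whose weights record success in the
``environment'' $H$. They define a relaxed value as the largest ratio between the payoff of such an object
and its total weight. The environment cancels from this ratio, which makes the relaxed value
multiplicative. What remains is to round an unnormalized strategy to a true one.

In our setting, fix the referee's question and outcome in $H$. Let $K^\theta_x$ be the operator for the
event that Bob, asked $\theta$ in $G$, answers $x$ there and is correct in $H$. Define $L^\theta_x$ in the
same way for Charlie. One would like to condition the state on success in $H$ and then play $G$. But the
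operators $\sum_xK^\theta_x$ and $\sum_xL^\theta_x$ depend on $\theta$, and so does the conditioned state.
This difficulty is serious, because players who may prepare their state after seeing $\theta$ usually win
with certainty.

We therefore measure the weight by the averages
\[
  K=\E_\theta\sum_xK^\theta_x,\qquad L=\E_\theta\sum_xL^\theta_x .
\]
These describe a strategy for $H$ in which each player invents a question for $G$ on his own. With this
normalization the players could cheat, by both putting all their weight on one favorable question of
probability $\alpha$. That would multiply their payoff by $\alpha^{-1}$ compared with the normalization. To
prevent it, we raise each player's operators to a power $p$. The factor becomes $\alpha^{1-2p}$, which is a
penalty once $p<1/2$. At $p=1/3$ the penalty is exactly large enough to make rounding possible.

For commuting operators the rounding is H\"older's inequality. In general we use the three-lines theorem.
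We place the relaxed strategy inside a holomorphic family on the strip $0\le\operatorname{Re}z\le1$. On one
edge of the strip the family describes true strategies, acting on a state that does not depend on $\theta$.
On the other edge the answers drop out, and Lieb's concavity theorem controls the dependence on $\theta$.
This step replaces the Cheeger rounding and the correlated sampling of \cite{DS14}.

\subsection{The relaxation $\rval$}

For the games in \eqref{eq:value} the relaxation is the quotient
\begin{equation}\label{eq:rval-intro}
  \rval(G)=\sup\ \frac{\E_\theta\sum_x\bra\psi F^\theta_x\ot(K^\theta_x)^{1/3}\ot(L^\theta_x)^{1/3}\ket\psi}
  {\bra\psi I\ot K^{1/3}\ot L^{1/3}\ket\psi}.
\end{equation}
The supremum is over all vectors $\psi$ and all positive semidefinite $K^\theta_x$ and $L^\theta_x$ for
which the denominator is positive. For $k$ players the exponent is $1/(k+1)$. The two properties that we
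need are the following.

\begin{lemma}[Multiplicativity]\label{lem:mult}
Any two $k$-player monogamy games satisfy $\rval(G\ot H)=\rval(G)\,\rval(H)$.
\end{lemma}

\begin{theorem}[Approximation]\label{thm:approx}
Every $k$-player monogamy game satisfies
\[
  \val(G)\le\rval(G)\le\val(G)^{1/(k+1)}.
\]
\end{theorem}

\subsection{Related work}

Tomamichel, Fehr, Kaniewski and Wehner \cite{TFKW13} introduced monogamy-of-entanglement games and computed
the repeated value of the BB84 game. For a uniform choice among $m$ measurements they proved
\[
  \val(G^{\ot n})\le\Bigl(\frac1m+\frac{m-1}{m}\,\gamma\Bigr)^n,\qquad
  \gamma=\max_{\theta\ne\theta'}\max_{x,x'}\ \bigl\lVert (F^\theta_x)^{1/2}(F^{\theta'}_{x'})^{1/2}\bigr\rVert .
\]
This bound is trivial as soon as two of the measurements are deterministic on a common state, however small
the value is. Johnston, Mittal, Russo and Watrous \cite{JMRW16} proved that the value is exactly
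multiplicative for two equally likely projective measurements. Colisson Palais, Escol\`a-Farr\`as and
Speelman \cite{CES25} bounded the repeated value of a particular game with quantum answers, and Naig and
Fenner \cite{NF26} showed that its value is not exactly multiplicative. For these specific games the
existing bounds are sharper than ours. What is new here is a bound for every game, in terms of the value alone.

Escol\`a-Farr\`as and Speelman \cite{ES26} study the number of copies in which at least one player errs.
Their tail bound for general games assumes that $\val(G^{\ot s})\le q^s$ for all $s$.
Theorem~\ref{thm:main} supplies this assumption with $q=\val(G)^{1/3}$. Theorem~\ref{thm:errors} counts the
players' errors separately.

Dinur, Steurer and Vidick \cite{DSV15} extended the analytical method to entangled projection games, using
unnormalized positive operators as we do. Exponential decay for all two-player entangled games was proved
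in \cite{OAI26a}; see also \cite{OAI26b,Jai26}. In those games the referee holds no register prepared by
the players. Their proofs do not give a rate linear in the gap, and by \cite{KR10} they cannot. The idea of
controlling the dependence on a question through the Jensen gap of an operator function appears in
\cite{OAI26a}, and it influenced our choice of a concave power.

Complex interpolation is a standard way to handle noncommuting operators in quantum information
\cite{Bei13,Wil15,SBT17}. Our use of it is closest in spirit to the chain rules for R\'enyi entropies of
Dupuis \cite{Dup15}.

\subsection{Organization}

Section~\ref{sec:technique} sets up the games and the relaxation. Section~\ref{sec:basic} proves
multiplicativity and treats a commutative special case of the rounding. Section~\ref{sec:general} gives the
rounding in general and derives Theorems~\ref{thm:main} and~\ref{thm:general}. Section~\ref{sec:errors}
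proves Theorem~\ref{thm:errors}, and Section~\ref{sec:cloning} proves Corollary~\ref{cor:cloning}.

\section{Technique}\label{sec:technique}

All registers are finite-dimensional Hilbert spaces, and $L(A)$ denotes the operators on $A$. We write
$X\preceq Y$ if $Y-X$ is positive semidefinite. We omit identity factors and reorder tensor factors when the
meaning is clear. Throughout, $k$ is the number of players and
\[
  p=\frac1{k+1}.
\]

\subsection{Games and operators}

\begin{definition}\label{def:game}
A \emph{$k$-player monogamy game} $G$ has a referee's register $R$, \emph{shares} $S_0,S_1,\dots,S_k$, and
answer registers $A_1,\dots,A_k$. It is specified by a distribution on a finite set of values $\theta$ and,
for each $\theta$,
\begin{itemize}
\item a question $s_j(\theta)$ for each player $j\in\{1,\dots,k\}$,
\item an isometry $W_\theta\colon R\to S_0\ot S_1\ot\cdots\ot S_k$,
\item a \emph{test} $M^\theta_j\in L(S_j\ot A_j)$ with $0\preceq M^\theta_j\preceq I$ for each player $j$.
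\end{itemize}
\end{definition}

The players prepare a state on $R\ot B$, where $B=B_1\ot\cdots\ot B_k$ and player $j$ keeps $B_j$. The
referee draws $\theta$, sends $s_j(\theta)$ to player $j$, and receives $A_j$ in return. She applies
$W_\theta$, discards $S_0$, and measures $\{M^\theta_j,\,I-M^\theta_j\}$ for each $j$. She accepts if all
$k$ tests pass.

We describe the players' channels by their adjoints. A \emph{strategy} $\Lambda$ is thus a family of unital
completely positive maps $\Lambda^s_j\colon L(A_j)\to L(B_j)$, one for each player $j$ and question $s$. Its
\emph{pass operators} are
\begin{equation}\label{eq:pass}
  N^\theta_j=\bigl(\id_{S_j}\ot\Lambda_j^{s_j(\theta)}\bigr)(M^\theta_j)\ \in\ L(S_j\ot B_j).
\end{equation}
On a state $\rho$ the players win with probability $\Tr(\rho\,P_G(\Lambda))$, where
\[
  P_G(\Lambda)=\E_\theta\ W_\theta^*\bigl(N^\theta_1\ot\cdots\ot N^\theta_k\bigr)W_\theta\ \in\ L(R\ot B).
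\]
The value of the game is $\val(G)=\sup_\Lambda\norm{P_G(\Lambda)}$, over all dimensions of the $B_j$.

To recover \eqref{eq:value}, take $k=2$, $s_j(\theta)=\theta$, $S_0=R$, and
\[
  W_\theta=\sum_x(F^\theta_x)^{1/2}\ot\ket x\ot\ket x,\qquad
  M^\theta_j=\sum_x\ket x\bra x\ot\ket x\bra x .
\]
Then $N^\theta_1=\sum_x\ket x\bra x\ot B^\theta_x$ with $B^\theta_x=\Lambda^\theta_1(\ket x\bra x)$, and
likewise for Charlie. Every measurement arises in this way, and
$P_G(\Lambda)=\E_\theta\sum_xF^\theta_x\ot B^\theta_x\ot C^\theta_x$.

\subsection{Products of games}

Let $G$ and $H$ be $k$-player monogamy games, and mark the data of $H$ with primes. In $G\ot H$ the referee
draws $\theta$ and $\theta'$ independently. Player $j$ receives $(s_j(\theta),s'_j(\theta'))$ and answers
with $A_j\ot A'_j$. The isometry is $W_\theta\ot W'_{\theta'}$, and the tests are
$M^\theta_j\ot M'^{\,\theta'}_j$. This is again a $k$-player monogamy game. For the games in
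\eqref{eq:value} it is the usual parallel repetition.

\subsection{Vector strategies}

Borrowing the terminology of \cite{DS14}, a \emph{vector strategy} is a family of completely positive maps
$\Lambda^s_j\colon L(A_j)\to L(B_j)$ that need not be unital. Its pass operators are still defined by
\eqref{eq:pass}, and they are positive semidefinite. Its \emph{weights} are the operators
\[
  K^s_j=\Lambda^s_j(I),\qquad K_j=\E_\theta K_j^{s_j(\theta)}
\]
on $B_j$. The numerator and denominator of our relaxation are
\[
  P^+_G(\Lambda)=\E_\theta\ W_\theta^*\bigl((N^\theta_1)^p\ot\cdots\ot(N^\theta_k)^p\bigr)W_\theta,
  \qquad
  T(\Lambda)=K_1^p\ot\cdots\ot K_k^p .
\]
The operator $T(\Lambda)$ plays the role that the trivial game plays in \cite{DS14}.

For Section~\ref{sec:cloning} it will be useful to bound games by operators on $R$, and not only by numbers.

\begin{definition}
An operator $Y\succeq0$ on $R$ is a \emph{bound} for $G$ if $P_G(\Lambda)\preceq Y\ot I$ for every strategy
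$\Lambda$. It is a \emph{relaxed bound} for $G$ if $P^+_G(\Lambda)\preceq Y\ot T(\Lambda)$ for every vector
strategy $\Lambda$. The \emph{relaxed value} $\rval(G)$ is the least $\lambda\ge0$ such that $\lambda I$ is
a relaxed bound.
\end{definition}

Note that $\val(G)$ is the least $\lambda$ such that $\lambda I$ is a bound. Theorem~\ref{thm:round} will
show that $I$ is always a relaxed bound, so $\rval(G)$ is finite. For the games in \eqref{eq:value} it equals
the quotient \eqref{eq:rval-intro}.

\begin{claim}\label{claim:relax}
Every relaxed bound is a bound. In particular, $\val(G)\le\rval(G)$.
\end{claim}

\begin{proof}
A strategy is a vector strategy with $T(\Lambda)=I$. Its pass operators satisfy
$0\preceq N^\theta_j\preceq I$, and hence $N^\theta_j\preceq(N^\theta_j)^p$. Inequalities between positive
semidefinite operators can be tensored, so $P_G(\Lambda)\preceq P^+_G(\Lambda)$.
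\end{proof}

\section{The Basic Approach}\label{sec:basic}

The two halves of the argument are the following statements about operator bounds.

\begin{theorem}\label{thm:tensor}
If $Y$ is a relaxed bound for $G$ and $Y'$ is a relaxed bound for $H$, then $Y\ot Y'$ is a relaxed bound for
$G\ot H$.
\end{theorem}

\begin{theorem}\label{thm:round}
If $Y$ is a bound for $G$, then $Y^p$ is a relaxed bound for $G$.
\end{theorem}

We prove the first one here, and then explain the second in a simple case.

\subsection{Canceling the environment}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Let $\Lambda$ be a vector strategy for $G\ot H$. It consists of maps
$\Lambda_j^{s,s'}\colon L(A_j\ot A'_j)\to L(B_j)$, with pass operators $N_j^{\theta,\theta'}$. We derive from
it vector strategies for the two factors.

For $H$, let each player invent his question in $G$ and discard his answer there:
\[
  \bar\Lambda_j^{s'}(X')=\E_\theta\Lambda_j^{s_j(\theta),\,s'}(I\ot X').
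\]
This is a vector strategy for $H$. Its averaged weights $K_j$ are those of $\Lambda$, so
$T(\bar\Lambda)=T(\Lambda)$. Denote its pass operators by $\bar N_j^{\theta'}$.

For $G$, fix $\theta'$ and give player $j$ the enlarged register $S'_j\ot B_j$. Define
\[
  \Gamma^s_j\colon L(A_j)\to L(S'_j\ot B_j),\qquad
  \Gamma^s_j(X)=\bigl(\id_{S'_j}\ot\Lambda_j^{s,\,s'_j(\theta')}\bigr)\bigl(X\ot M'^{\,\theta'}_j\bigr).
\]
The map $X\mapsto X\ot M'^{\,\theta'}_j$ is completely positive, so $\Gamma$ is a vector strategy for $G$. Its
pass operators and its averaged weights are
\[
  \bigl(\id_{S_j}\ot\Gamma_j^{s_j(\theta)}\bigr)(M^\theta_j)=N_j^{\theta,\theta'},
  \qquad
  \E_\theta\Gamma_j^{s_j(\theta)}(I)=\bar N_j^{\theta'} .
\]
So the weights of $\Gamma$ are exactly the pass operators of $\bar\Lambda$. Since $Y$ is a relaxed bound for $G$,
\[
  \E_\theta\ W_\theta^*\Bigl(\bigotimes_j(N_j^{\theta,\theta'})^p\Bigr)W_\theta
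  \ \preceq\ Y\ot\bigotimes_j(\bar N_j^{\theta'})^p .
\]
Tensor both sides with the identity on $S'_0$, conjugate by $W'_{\theta'}$, and average over $\theta'$. We obtain
\[
  P^+_{G\ot H}(\Lambda)\ \preceq\ Y\ot P^+_H(\bar\Lambda)\ \preceq\ Y\ot Y'\ot T(\bar\Lambda)
  \ =\ Y\ot Y'\ot T(\Lambda).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mult}]
Theorem~\ref{thm:tensor} gives $\rval(G\ot H)\le\rval(G)\,\rval(H)$. For the converse we may assume that both
factors are positive. Let $0\le\lambda<\rval(G)$. There are then $\Lambda$ and $\psi$ with
$\bra\psi P^+_G(\Lambda)\ket\psi>\lambda\bra\psi T(\Lambda)\ket\psi$. Choose $\lambda'$, $\Lambda'$ and $\psi'$ in
the same way for $H$. Both $P^+$ and $T$ factor on the vector strategy $\Lambda\ot\Lambda'$. Hence the vector
$\psi\ot\psi'$ shows that $\rval(G\ot H)>\lambda\lambda'$.
\end{proof}

\subsection{Approximation bound for scalar weights}\label{sec:scalar}

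This subsection is not needed later, but it shows where the exponent comes from. Suppose that in
\eqref{eq:rval-intro} the $K^\theta_x$ and $L^\theta_x$ are positive numbers, and that $\psi$ is a unit vector in
$R$. Put $K^\theta=\sum_xK^\theta_x$ and $L^\theta=\sum_xL^\theta_x$. The natural rounding lets Bob answer $x$ with
probability $b^\theta_x=K^\theta_x/K^\theta$, and Charlie with probability $c^\theta_x=L^\theta_x/L^\theta$. Let $x$
be the outcome of the referee's measurement on $\psi$. By H\"older's inequality for three factors,
\begin{align*}
  \E_{\theta,x}(K^\theta_xL^\theta_x)^{1/3}
  &=\E_{\theta,x}(b^\theta_xc^\theta_x)^{1/3}(K^\theta)^{1/3}(L^\theta)^{1/3}\\
  &\le\Bigl(\E_{\theta,x}b^\theta_xc^\theta_x\Bigr)^{1/3}K^{1/3}L^{1/3}
  \ \le\ \val(G)^{1/3}K^{1/3}L^{1/3}.
\end{align*}
One factor pays for winning, and each player needs one further factor to normalize his weights. With $k$ players
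there are $k+1$ factors.

\section{General vector strategies}\label{sec:general}

\subsection{Two analytic facts}

\begin{fact}[Three-lines theorem]\label{fact:lines}
Let $v$ be a bounded continuous map from the strip $0\le\operatorname{Re}z\le1$ to a finite-dimensional Hilbert
space, holomorphic in the interior. If $\norm{v(z)}\le C$ on both edges of the strip, then $\norm{v(z)}\le C$
everywhere in it.
\end{fact}

\begin{fact}[Lieb \cite{Lie73}, Ando \cite{And79}]\label{fact:lieb}
For $0\le\alpha\le1$, the map $(X,X')\mapsto X^\alpha\ot X'^{\,1-\alpha}$ is jointly concave on pairs of positive
definite matrices, with respect to $\preceq$.
\end{fact}

We use the second fact in the following form.

\begin{corollary}\label{cor:lieb}
Let $X_1,\dots,X_k$ be finitely supported random positive definite matrices, with an arbitrary joint distribution.
Then
\[
  \E\bigl[X_1^{1/k}\ot\cdots\ot X_k^{1/k}\bigr]\preceq(\E X_1)^{1/k}\ot\cdots\ot(\E X_k)^{1/k}.
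\]
\end{corollary}

\begin{proof}
The case $k=1$ is trivial. For $k\ge2$ put $X'=\bigotimes_{j\ge2}X_j^{1/(k-1)}$. By Fact~\ref{fact:lieb} the left
side is at most $(\E X_1)^{1/k}\ot(\E X')^{(k-1)/k}$. Now apply the induction hypothesis to $\E X'$, and use that
$t\mapsto t^{(k-1)/k}$ is operator monotone.
\end{proof}

\subsection{Approximation bound: proof of Theorem~\ref{thm:round}}

Let $Y$ be a bound for $G$ and let $\Lambda$ be a vector strategy. We must show that
$P^+_G(\Lambda)\preceq Y^p\ot T(\Lambda)$.

For $\eta>0$, the operator $Y+\eta I$ is still a bound, and the maps $X\mapsto\Lambda^s_j(X)+\eta\Tr(X)I$ still form
a vector strategy. Both sides of the desired inequality are continuous as $\eta\to0$. So we may assume that $Y$ and
all the $K^s_j$ are positive definite. Then so are the $K_j$. We abbreviate $K^\theta_j=K_j^{s_j(\theta)}$.

The pass operators may still be singular. For $N\succeq0$ with spectral projections $\Pi_\lambda$, we set
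$N^z=\sum_{\lambda>0}\lambda^z\,\Pi_\lambda$. This is an entire function of $z$. It is a contraction for imaginary
$z$, and it is the usual power for $z>0$.

\subsubsection{A holomorphic family}

Fix a vector $\psi\in R\ot B$ and put
\[
  \phi=\bigl(Y^{p/2}\ot K_1^{p/2}\ot\cdots\ot K_k^{p/2}\bigr)\psi,
  \qquad\text{so that}\qquad
  \norm\phi^2=\bra\psi Y^p\ot T(\Lambda)\ket\psi .
\]
For complex $z$ define operators on $S_j\ot B_j$ by
\[
  D^\theta_j(z)=(N^\theta_j)^{\frac z2}\ (K^\theta_j)^{\frac{1-z}{2k}-\frac z2}\ K_j^{-\frac{1-z}{2k}},
\]
and define
\[
  v_\theta(z)=\bigl(D^\theta_1(z)\ot\cdots\ot D^\theta_k(z)\bigr)\,W_\theta\,Y^{-z/2}\,\phi .
\]
We regard $v(z)=(v_\theta(z))_\theta$ as one vector, with $\norm{v(z)}^2=\E_\theta\norm{v_\theta(z)}^2$. The map $v$
is entire. It is bounded on the strip, because the norm of each factor depends only on $\operatorname{Re}z$.

Since $(1-p)/k=p$, the middle factor of $D^\theta_j$ disappears at $z=p$, and
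$D^\theta_j(p)=(N^\theta_j)^{p/2}K_j^{-p/2}$. The operators $K_j$ act on $B$, so they commute with $W_\theta$ and
$Y$. Therefore
\begin{equation}\label{eq:interior}
  v_\theta(p)=\Bigl(\bigotimes_j(N^\theta_j)^{p/2}\Bigr)W_\theta\,\psi,
  \qquad
  \norm{v(p)}^2=\bra\psi P^+_G(\Lambda)\ket\psi .
\end{equation}

For the two edges we fix a real number $t$ and put
\[
  \tau=\frac{(k+1)\,t}{2k},\qquad
  \phi_t=\Bigl(Y^{-it/2}\ot\bigotimes_jK_j^{it/(2k)}\Bigr)\phi .
\]
The vector $\phi_t$ does not depend on $\theta$, and $\norm{\phi_t}=\norm\phi$.

\subsubsection{The edge where the answers drop out}

\begin{lemma}\label{lem:left}
$\norm{v(it)}\le\norm\phi$.
\end{lemma}

\begin{proof}
We have
\[
  D^\theta_j(it)=\Bigl[(N^\theta_j)^{it/2}(K^\theta_j)^{-i\tau}\Bigr]\,
  (K^\theta_j)^{1/(2k)}\,K_j^{-1/(2k)}\,K_j^{it/(2k)} .
\]
The operator in brackets is a contraction. The other factors act on $B_j$ only, so they commute with the isometry
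$W_\theta$. Put $\xi=\bigl(\bigotimes_jK_j^{-1/(2k)}\bigr)\phi_t$, which does not depend on $\theta$. Then
\[
  \norm{v_\theta(it)}\le\Bigl\lVert\bigotimes_j(K^\theta_j)^{1/(2k)}\,\xi\Bigr\rVert .
\]
We square, average over $\theta$, and apply Corollary~\ref{cor:lieb}:
\[
  \norm{v(it)}^2\le\bra\xi\ \E_\theta\bigotimes_j(K^\theta_j)^{1/k}\ \ket\xi
  \le\bra\xi\bigotimes_jK_j^{1/k}\ket\xi=\norm{\phi_t}^2 .\qedhere
\]
\end{proof}

\subsubsection{The edge of true strategies}

\begin{lemma}\label{lem:right}
$\norm{v(1+it)}\le\norm\phi$.
\end{lemma}

\begin{proof}
For each player $j$ and question $s$ define
\[
  U^s_j=(K^s_j)^{-1/2-i\tau},\qquad
  \tilde\Lambda^s_j(X)=(U^s_j)^*\,\Lambda^s_j(X)\,U^s_j .
\]
The map $\tilde\Lambda^s_j$ is completely positive, and $\tilde\Lambda^s_j(I)=(U^s_j)^*K^s_j\,U^s_j=I$. It depends
only on the player's own question. So $\tilde\Lambda$ is a true strategy. Writing $U^\theta_j=U_j^{s_j(\theta)}$,
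its pass operators are $(U^\theta_j)^*N^\theta_j\,U^\theta_j$.

On this edge,
\[
  D^\theta_j(1+it)=(N^\theta_j)^{it/2}\,(N^\theta_j)^{1/2}\,U^\theta_j\,K_j^{it/(2k)} ,
\]
and the first factor is a contraction. With $\chi=Y^{-1/2}\phi_t$, it follows that
\[
  \norm{v(1+it)}^2\le\E_\theta\Bigl\lVert\Bigl(\bigotimes_j(N^\theta_j)^{1/2}U^\theta_j\Bigr)W_\theta\,\chi\Bigr\rVert^2
  =\bra\chi P_G(\tilde\Lambda)\ket\chi .
\]
Since $Y$ is a bound for $G$, the right side is at most $\bra\chi Y\ot I\ket\chi=\norm{\phi_t}^2$.
\end{proof}

By Lemmas~\ref{lem:left} and~\ref{lem:right} and Fact~\ref{fact:lines}, we have $\norm{v(p)}\le\norm\phi$. In view of
\eqref{eq:interior}, this says that
\[
  \bra\psi P^+_G(\Lambda)\ket\psi\le\bra\psi Y^p\ot T(\Lambda)\ket\psi .
\]
As $\psi$ was arbitrary, Theorem~\ref{thm:round} is proved. \qed

\subsection{Proof of the main theorems}

Apply Theorem~\ref{thm:round} to $Y=\val(G)\,I$. This gives $\rval(G)\le\val(G)^p$, which together with
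Claim~\ref{claim:relax} proves Theorem~\ref{thm:approx}. By Theorem~\ref{thm:approx} and Lemma~\ref{lem:mult},
\[
  \val(G_1\ot\cdots\ot G_n)\le\rval(G_1\ot\cdots\ot G_n)=\prod_i\rval(G_i)\le\prod_i\val(G_i)^p .
\]
This is Theorem~\ref{thm:general}. Taking $k=2$ and $G_i=G$ gives the upper bound of Theorem~\ref{thm:main}. \qed

\section{Few Errors: Proof of Theorem~\ref{thm:errors}}\label{sec:errors}

For $\lambda\ge0$, let $G_\lambda$ be the game in which the referee forgives each failed test independently with
probability $e^{-\lambda}$. That is, each test $M$ of $G$ is replaced by
\[
  M_\lambda=M+e^{-\lambda}(I-M).
\]
This is a monogamy game with the same strategies as $G$. Any strategy and state win $G_\lambda^{\ot n}$ with
probability $\E e^{-\lambda Z}$. In a single copy, the number of failures lies in $[0,k]$ and has mean at least
$\err(G)$. So Hoeffding's lemma gives
\begin{equation}\label{eq:hoeffding}
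  \val(G_\lambda)\le\exp\bigl(-\lambda\err(G)+\lambda^2k^2/8\bigr).
\end{equation}

Applying Theorem~\ref{thm:general} to $G_\lambda$ would lose a factor of $k+1$ in the threshold. We avoid this loss
by using the slack in Claim~\ref{claim:relax}.

\begin{lemma}\label{lem:soft}
Every strategy $\Lambda$ for $G^{\ot n}$ satisfies
$P_{G_{p\lambda}^{\ot n}}(\Lambda)\preceq P^+_{G_\lambda^{\ot n}}(\Lambda)$.
\end{lemma}

\begin{proof}
By concavity, $(m+(1-m)e^{-\lambda})^p\ge m+(1-m)e^{-p\lambda}$ for all $m\in[0,1]$. Hence
$(M_\lambda)^p\succeq M_{p\lambda}$ for every test $M$.

Fix the referee's random choices and a player. Let $M^{(1)},\dots,M^{(n)}$ be his $n$ tests, and let $\Phi$ be the
unital completely positive map in \eqref{eq:pass}. The function $t\mapsto t^p$ is operator concave, so the
Choi--Davis inequality \cite{Cho74} gives $\Phi(X)^p\succeq\Phi(X^p)$ for all $X\succeq0$. Therefore
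\[
  \Phi\Bigl(\bigotimes_iM^{(i)}_\lambda\Bigr)^p
  \succeq\Phi\Bigl(\bigotimes_i(M^{(i)}_\lambda)^p\Bigr)
  \succeq\Phi\Bigl(\bigotimes_iM^{(i)}_{p\lambda}\Bigr).
\]
The left side is the $p$-th power of his pass operator in $G_\lambda^{\ot n}$. The right side is his pass operator
in $G_{p\lambda}^{\ot n}$. Tensor over the players, conjugate by the referee's isometry, and average.
\end{proof}

A strategy has $T(\Lambda)=I$. So by Lemma~\ref{lem:soft}, Lemma~\ref{lem:mult} and Theorem~\ref{thm:approx},
\[
  \E e^{-p\lambda Z}\le\rval(G_\lambda^{\ot n})\le\val(G_\lambda)^{pn}.
\]
Markov's inequality and \eqref{eq:hoeffding} now give
\[
  \Pr\bigl[Z\le(\err(G)-\delta)n\bigr]\le\exp\bigl(pn\,(-\lambda\delta+\lambda^2k^2/8)\bigr).
\]
For $\lambda=4\delta/k^2$ the right side is $\exp(-2p\delta^2n/k^2)$, as claimed. \qed

\section{Uncloneability}\label{sec:cloning}

\subsection{Games with a prescribed marginal}

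Let $\sigma$ be a density operator on $R$. Define $\val_\sigma(G)$ as the supremum of $\Tr(\rho\,P_G(\Lambda))$ over
all strategies $\Lambda$ and all states $\rho$ on $R\ot B$ with $\Tr_B\rho=\sigma$. Restricting $R$ to the support of
$\sigma$ does not change this quantity, so we assume that $\sigma$ is positive definite.

\begin{lemma}\label{lem:dual}
There is a bound $Y$ for $G$ with $\Tr(\sigma Y)=\val_\sigma(G)$.
\end{lemma}

\begin{proof}
For $\mu\succeq0$ on $R$, let $f(\mu)$ be the supremum of $\Tr(\rho\,P_G(\Lambda))$ over all strategies and all
$\rho\succeq0$ with $\Tr_B\rho=\mu$. Then $f$ is positively homogeneous and $0\le f(\mu)\le\Tr\mu$.

The function $f$ is also superadditive. Given $(\Lambda,\rho)$ and $(\Lambda',\rho')$, let player $j$ use the
register $B_j\oplus B'_j$ and the direct sum of his two maps. Place $\rho$ on the first summands and $\rho'$ on the
second. Then the marginals add, and so do the payoffs.

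Hence $f$ is concave. As $\sigma$ is an interior point of the positive semidefinite cone, there is a Hermitian $Y$
with
\[
  f(\mu)\le f(\sigma)+\Tr\bigl(Y(\mu-\sigma)\bigr)\qquad\text{for all }\mu\succeq0 .
\]
The choices $\mu=0$ and $\mu=2\sigma$ give $\Tr(Y\sigma)=f(\sigma)$. Thus $0\le f(\mu)\le\Tr(Y\mu)$ for all
$\mu\succeq0$. It follows that $Y\succeq0$, and that $\Tr(\rho\,P_G(\Lambda))\le\Tr(\rho\,(Y\ot I))$ for every
strategy and every $\rho\succeq0$.
\end{proof}

\begin{theorem}\label{thm:marginal}
Any $k$-player monogamy games $G_i$ and density operators $\sigma_i$ on their referees' registers satisfy
\[
  \val_{\sigma_1\ot\cdots\ot\sigma_n}(G_1\ot\cdots\ot G_n)\le\prod_{i=1}^n\val_{\sigma_i}(G_i)^{1/(k+1)}.
\]
\end{theorem}

\begin{proof}
Let $Y_i$ be the bound for $G_i$ given by Lemma~\ref{lem:dual}. By Theorem~\ref{thm:round},
Theorem~\ref{thm:tensor} and Claim~\ref{claim:relax}, the operator $Y_1^p\ot\cdots\ot Y_n^p$ is a bound for the
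product game. So the left side is at most $\prod_i\Tr(\sigma_iY_i^p)$. Finally,
$\Tr(\sigma_iY_i^p)\le(\Tr\sigma_iY_i)^p$ by Jensen's inequality in an eigenbasis of $Y_i$.
\end{proof}

\subsection{Encryption schemes: proof of Corollary~\ref{cor:cloning}}

Let $\bar\rho=\E_x\rho_{\theta,x}$, which does not depend on $\theta$. We restrict the ciphertext space to the support
of $\bar\rho$, and let $R$ be a copy of this space. With transposes taken in a fixed basis $\{\ket a\}$, put
\[
  F^\theta_x=\Pr[x]\,\bigl(\bar\rho^{-1/2}\rho_{\theta,x}\,\bar\rho^{-1/2}\bigr)^{\mathsf T},\qquad
  \ket\Omega=\sum_a\ket a\ot\bar\rho^{1/2}\ket a,\qquad
  \sigma=\bar\rho^{\,\mathsf T}.
\]
Because the scheme is balanced, $\{F^\theta_x\}_x$ is a measurement for every $\theta$. Let $G$ be the game in which
the referee performs this measurement, and all $k$ players receive $\theta$ and must name the outcome.

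The state $\Omega$ has marginal $\sigma$ on $R$. Measuring $R$ gives $x$ with probability $\Pr[x]$, and leaves the
second register in the state $\rho_{\theta,x}$. So a cloning attack is the same as a strategy for $G$ whose state is
obtained by applying a channel to the second register of $\Omega$. Since $\Omega$ purifies $\sigma$, these are
exactly the states with marginal $\sigma$. Hence $c=\val_\sigma(G)$.

The same construction turns $n$ independent copies of the scheme into $G^{\ot n}$ with marginal $\sigma^{\ot n}$.
The corollary now follows from Theorem~\ref{thm:marginal}. \qed

\section{Conclusions}

The best exponent in Theorem~\ref{thm:general} lies between $1/(k+1)$ and $1/k$, and we have not determined it.
For $k=1$ the value is exactly multiplicative by semidefinite duality \cite{KW00}, which suggests that the answer
may be $1/k$. The example in Appendix~\ref{app:hat} gives different questions to different players. For the games
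of Theorem~\ref{thm:main} the best exponent could therefore be larger than $1/2$.

We used that the referee draws $\theta$ independently of her register. This is why Corollary~\ref{cor:cloning}
requires a balanced scheme. We do not know whether the assumption can be removed. All our bounds concern
computationally unbounded players, and it would be interesting to have a version in which the rounded strategy is
efficient.

\appendix

\section{A Hat-Guessing Game}\label{app:hat}

The following game shows that the exponent in Theorem~\ref{thm:general} is at most $1/k$. It combines the idea of
Feige's counterexample to exact multiplicativity \cite{Fei91} with the folklore modular-sum strategy for hat puzzles.

Fix an integer $m\ge2$. The register $R$ is trivial. The referee draws $\theta=(i,u)$ uniformly from
$\{1,\dots,k\}\times\mathbb Z_m$. She tells $i$ to all players, and tells $u$ to all players except player $i$. Player
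$i$ passes his test if he answers $u$, and the other players always pass. This is a $k$-player monogamy game, which
we call $G_m$.

\begin{claim}
$\val(G_m)=1/m$, and $\val(G_m^{\ot k})\ge\dfrac{k!}{k^k}\cdot\dfrac1m$.
\end{claim}

\begin{proof}
The answer of player $i$ is independent of $u$, which gives the first statement.

In $G_m^{\ot k}$, the $k$ indices are distinct with probability $k!/k^k$. In that case each player sees all but one of
the numbers $u_1,\dots,u_k$. He guesses the missing one so that the sum is zero. All guesses are correct if
$u_1+\dots+u_k=0$, which happens with probability $1/m$.
\end{proof}

Suppose that $\val(G^{\ot n})\le\val(G)^{cn}$ for all $k$-player monogamy games and all $n$. Then
$k!/k^k\le m^{1-ck}$ for every $m$, and so $c\le1/k$.

\end{document}
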